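\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\End{\operatorname{End}}
\let\eps=\varepsilon \let\phe=\varphi

\begin{document}
\title{Sharp linearization theorems for holomorphic self-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In one complex variable, all germs with a given irrationally indifferent multiplier are linearizable if and only if the multiplier satisfies the Bryuno condition ([Br], [Y]). In several variables the Bryuno condition is still sufficient, and it has long been asked whether it is necessary (see, e.g., [A1], [A2]). In this paper we show that it is not. We replace it by a weaker condition, which we prove to be necessary and sufficient, in any dimension, in two situations: for self-maps having a positive-dimensional manifold of fixed points, and for germs whose eigenvalues are all multiple.

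We were led to the problem by the first situation. Let $S$ be a submanifold of codimension $m$ of a complex manifold $M$, and let $\End(M,S)$ be the set of germs of holomorphic self-maps of $M$ fixing $S$ pointwise. When $m=1$, Abate, Bracci and Tovena [ABT, Prop.~8.1(iii)] observed that a linearizable invariant disk crosses $S$ at any point where the normal multiplier satisfies the Bryuno condition; the other irrational multipliers are left undecided in [ABT, Remark~8.1]. Their argument rests on P\"oschel's theorem [P\"o], which works for every $m$. Linearization in a whole neighborhood of the point was obtained by Nishimura [N] in the attracting case, and by R\"ussmann [R\"u] and Raissy [Ra] under conditions of Bryuno type.

Take $\lambda\in(\C^*)^m$ and set $\Lambda=\operatorname{diag}(\lambda_1,\ldots,\lambda_m)$. For $k\in\N^m$ with $|k|=k_1+\cdots+k_m\ge2$ put
$$
\eps(k)=\min_i|\lambda^k-\lambda_i|,\qquad \omega(N)=\min_{2\le|k|\le N}\eps(k).
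$$
We say that $\lambda$ is {\it non-resonant} if $\eps(k)$ never vanishes; repeated eigenvalues are allowed. The Bryuno condition is $\sum_N N^{-2}\log^+(1/\omega(N))<\infty$. It records the size of the small divisors, but it forgets the directions $k/|k|$ in which they occur. The right condition uses both.

Write $\|x^k\|_D=\max_{x\in D}|x^k|$. Starting from the closed unit polydisk $D_0=\overline\Delta{}^m$, define compact Reinhardt sets by
\begin{equation}\label{sieve}
D_{j+1}=\bigl\{x\in D_j \bigm| |x^k|\le e^{-2^j}\|x^k\|_{D_j}\ \hbox{ whenever }\ \eps(k)<e^{-2^j}\bigr\}.
\end{equation}
We shall say that $\lambda$ satisfies the {\it Reinhardt condition} if $\bigcap_jD_j$ is a neighborhood of the origin. Each small divisor thus cuts a cap off the current set. The Bryuno condition is what one gets by shrinking the whole set homothetically instead, and for $m=1$ the two conditions agree (Remark~\ref{rembr}). Our main result is the following.

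\begin{theorem}\label{main}
Let $\lambda\in(\C^*)^m$ be non-resonant, let $S\subset M$ be a submanifold of codimension $m$ and of positive dimension, and take $p\in S$. Then the following assertions about germs at $p$ of maps $f\in\End(M,S)$ are equivalent:
\begin{itemize}
\item[(a)] $\lambda$ satisfies the Reinhardt condition;
\item[(b)] whenever the action of $df$ on the normal space $N_{S,p}$ is conjugate to $\Lambda$, there is an invariant germ of $m$-dimensional manifold through $p$, transversal to $S$, on which $f$ is holomorphically conjugate to $\Lambda$;
\item[(c)] whenever the action of $df$ on $N_{S,q}$ is conjugate to $\Lambda$ for all $q\in S$ near $p$, the map $f$ is holomorphically conjugate near $p$ to $(x,u)\mapsto(\Lambda x,u)$.
\end{itemize}
\end{theorem}

The same condition applies to the classical problem of Siegel:

\begin{theorem}\label{siegel}
Let $\lambda\in(\C^*)^m$ be non-resonant. If $\lambda$ satisfies the Reinhardt condition, then every germ of holomorphic self-map of $(\C^m,0)$ with linear part $\Lambda$ is holomorphically linearizable. The converse holds if every eigenvalue of $\Lambda$ is multiple.
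\end{theorem}

If all germs with linear part $\Lambda$ are linearizable, then $\eps(k)\ge C^{-|k|}$ for some $C$; this is the classical obstruction going back to Cremer [C]. It turns out that the divisors can actually be this small.

\begin{theorem}\label{example}
For every $m\ge2$ there is $\lambda\in(S^1)^m$, with multiplicatively independent entries, which satisfies the Reinhardt condition although $\eps(k)\le4\pi e^{2-|k|}$ for infinitely many $k$. In particular $\lambda$ violates the Bryuno condition, and yet every germ with linear part $\Lambda$ is linearizable.
\end{theorem}

We have not been able to prove the converse in Theorem~\ref{siegel} when some eigenvalue is simple. Remark~\ref{missing} says exactly what is missing.

Sufficiency (Section~2) is proved by the majorant method of Siegel [S], with a counting argument descending from those of Bryuno [Br] and P\"oschel [P\"o]. Superadditive functions were used for the same purpose in one variable by Davie [D].

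The main work is necessity, where one must rule out cancellations among the terms of the linearizing series. In one variable Yoccoz does this by renormalization. Our method is different, and does not use his theorem. In Section~3 we show that a single scalar equation for an invariant graph can simulate a triangular system of such equations, of arbitrary length. In Section~4 we build triangular systems whose solutions are explicit polynomials, following the cuts in \eqref{sieve} one at a time. The device making this possible is Oka's lifting of a polynomial polyhedron to a submanifold of a polydisk [O], with bounds supplied by the Ohsawa--Takegoshi theorem [OT]. Theorems~\ref{main} and~\ref{siegel} are deduced in Section~5. Finally, Section~6 contains the proof of Theorem~\ref{example} and two consequences for self-maps fixing a submanifold.

\section{The Reinhardt condition}

We begin by recasting the Reinhardt condition in a more flexible form. We denote by $e_1,\ldots,e_m$ the canonical basis of $\Z^m$.

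\begin{defi}
A {\it gauge} is a function $H\colon\N^m\to[0,\infty)$ of the form $H(k)=-\log\|x^k\|_D$, where $D\subseteq\overline\Delta{}^m$ is a compact neighborhood of the origin.
\end{defi}

For instance, $|k|$ is a gauge. Every gauge is superadditive:
$$
H(k+k')\ge H(k)+H(k').
$$
If $H'$, $H''$ are the gauges of $D'$, $D''$ and $a,b>0$, then $aH'+bH''$ is the gauge of the set of points $x$ with $|x_i|=|x'_i|^a|x''_i|^b$ for some $x'\in D'$, $x''\in D''$ and all $i$.

\begin{defi}
Let $R=\{R(t)\}_{t>0}$ be a decreasing family of subsets of $\N^m\setminus\{0\}$. A {\it barrier} for $R$ is a nondecreasing family of gauges $\{H_t\}_{t\ge0}$ such that $H_t(k)\le C|k|$ for a constant $C$ independent of $t$ and $k$, and
$$
H_t(k)-H_s(k)\ge t-s\qquad\hbox{whenever $0\le s<t$ and $k\in R(t)$.}
$$
\end{defi}

Adding barriers, we see that a finite union of families has a barrier if and only if each of them does.

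\begin{lemma}\label{discrete}
Let $Q>1$ and $\theta>0$. Let $\{h_j\}_{j\ge j_0}$ be a nondecreasing sequence of gauges such that $h_j(k)\le C|k|$ and
$$
h_{j+1}(k)-h_j(k)\ge\theta Q^j\qquad\hbox{for all $k\in R(Q^j)$ with $|k|\le Q^{2j}$.}
$$
Then $R$ has a barrier.
\end{lemma}

\begin{proof}
Adding $\theta|k|\sum_{j_0\le i<j}Q^{-i}$ to $h_j$ we can drop the restriction $|k|\le Q^{2j}$. Put $H_t(k)=t|k|$ for $t<Q^{j_0}$. For $t=Q^j$ put $H_t(k)=Q^{j_0}|k|+(Q/\theta)h_j(k)$, and interpolate linearly in between. If $k\in R(t)$ and $Q^j\le t$ then $k\in R(Q^j)$, and so $s\mapsto H_s(k)$ has slope at least $1$ on $[Q^j,Q^{j+1}]$.
\end{proof}

For $\mu\in\C^*$ set
$$
R_\mu(t)=\bigl\{k\in\N^m\bigm| |k|\ge2,\ |\lambda^k-\mu|<e^{-t}\bigr\}.
$$
The two families we shall need are
$$
\mathcal R(t)=\bigcup_{i=1}^mR_{\lambda_i}(t),\qquad
\mathcal R^*(t)=R_1(t)\cup\bigcup_{i=1}^m\{k\in R_{\lambda_i}(t)\mid k_i=0\}.
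$$
Notice that if $\lambda$ is non-resonant then $\lambda^k\ne1$ for all $k\in\N^m\setminus\{0\}$.

\begin{prop}\label{barrier}
The vector $\lambda$ satisfies the Reinhardt condition if and only if $\mathcal R$ has a barrier.
\end{prop}

\begin{proof}
In one direction, apply Lemma~\ref{discrete} to the gauges of the sets \eqref{sieve}. Conversely, given a barrier, let
$$
E_j=\bigl\{x\bigm| |x^k|\le\exp\bigl(-2H_{2^{j-1}}(k)\bigr)\hbox{ for all $k$}\bigr\}.
$$
These sets decrease, lie in $\overline\Delta{}^m$, and contain the polydisk of radius $e^{-2C}$. Since $2H_{2^{j-1}}$ is a gauge, it is the gauge of $E_j$. Assume that $E_j\subseteq D_j$. For $x\in E_{j+1}$ and $k\in\mathcal R(2^j)$ we get $|x^k|\le e^{-2^j}\|x^k\|_{E_j}\le e^{-2^j}\|x^k\|_{D_j}$, and so $E_{j+1}\subseteq D_{j+1}$.
\end{proof}

\begin{lemma}\label{weak}
If $\mathcal R$ has a barrier, then so does $\mathcal R^*$.
\end{lemma}

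\begin{proof}
We only have to deal with $R_1$. Let $\{H_t\}$ be a barrier for $\mathcal R$. Given $w\in R_1(2^j)$, choose $i$ with $w_i\ge|w|/m$ and put $k=w+e_i$. Then $k\in\mathcal R(2^{j-1})$ as soon as $j$ is larger than a constant depending on $\lambda$. On $\overline\Delta{}^m$ we have $|x^w|^{1+1/w_i}\le|x^k|\le|x^w|$; hence
$$
H_t(w)\le H_t(k)\le H_t(w)+mC.
$$
The gauges $h_j=H_{2^{j-2}}$ therefore satisfy $h_{j+1}(w)-h_j(w)\ge2^{j-2}-mC\ge2^{j-3}$ for large $j$, and Lemma~\ref{discrete} applies.
\end{proof}

\begin{remark}\label{rembr}
Let $N(t)=\inf\{|k|\mid k\in\mathcal R(t)\}$. Then
$$
\int_0^\infty\frac{dt}{N(t)}=\sum_{N\ge2}\frac{\log^+(1/\omega(N))}{N(N+1)}.
$$
So under the Bryuno condition $H_t(k)=|k|\int_0^tds/N(s)$ is a barrier. Conversely, a barrier of the form $a(t)|k|$ satisfies $a(t)\ge\int_0^tds/N(s)$. When $m=1$ every gauge has this form, and thus the Reinhardt and Bryuno conditions coincide.
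\end{remark}

\section{Counting small divisors}

In this section $\lambda$ is non-resonant. By a {\it tree of weight $k$} we mean a finite plane rooted tree in which every internal vertex has at least two children, and whose leaves are colored with $1,\ldots,m$, the color $i$ being used $k_i$ times. Any set $B$ of leaves has a weight $k_B\in\N^m$, counting its colors. For an internal vertex $v$ we denote by $k_v$ the weight of the set of leaves below $v$.

\begin{prop}\label{count}
Assume that $\mathcal R^*$ has a barrier. Then there is a constant $C'$ such that for every $\mu\in\{1,\lambda_1,\ldots,\lambda_m\}$ and every tree of weight $k$ we have
\begin{equation}\label{treebound}
\sum_v\log^+\frac1{|\lambda^{k_v}-\mu|}\le C'|k|,
\end{equation}
where $v$ runs over the internal vertices.
\end{prop}

\begin{proof}
Put $t_j=4^j$ and $s_j=t_j/2$, and fix $j_0$ large, depending only on $\lambda$. For $j\ge j_0$ let $V_j$ be the set of internal vertices with $|\lambda^{k_v}-\mu|<e^{-t_j}$, and let $n_j$ be its cardinality. The left-hand side of \eqref{treebound} is at most $t_{j_0}|k|+4\sum_jt_jn_j$, so we must bound the last sum.

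The set $V_j$ inherits the structure of a forest. For $v\in V_j$ let $B_j(v)$ be the set of leaves whose nearest ancestor in $V_j$ is $v$. These sets, together with the set of leaves having no ancestor in $V_j$, form a partition of the leaves. Since $V_{j+1}\subseteq V_j$, this partition becomes coarser as $j$ grows.

When $\mu=\lambda_i$ we need a small modification. For each minimal $v\in V_j$ having a leaf of color $i$ below it, we {\it mark at level $j$} one such leaf. When $\mu=1$ nothing is marked. Let $P_j$ be the partition obtained from the previous one by splitting off, as singletons, all leaves marked at some level $\ge j$. Then $P_j$ still refines $P_{j+1}$.

Call $v\in V_j$ {\it good} if it has at most one child in the forest $V_j$, and $B_j(v)$ contains no leaf marked at a level $>j$. At least half of the vertices of a forest have at most one child. Hence the number $g_j$ of good vertices satisfies
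\begin{equation}\label{good}
g_j\ge\tfrac12n_j-\sum_{j'>j}n_{j'}.
\end{equation}

We claim that the block of $P_j$ left by a good vertex $v$ has weight in $\mathcal R^*(s_j)$. There are three cases.
\begin{itemize}
\item If $v$ is minimal and no leaf below it is marked at level $j$, the weight is $k_v$. Either $\mu=1$, or $\mu=\lambda_i$ and $(k_v)_i=0$; so $k_v\in\mathcal R^*(t_j)$.
\item If $v$ is minimal and has a marked leaf, the weight is $w=k_v-e_i\ne0$, and $|\lambda^w-1|<e^{-t_j}/|\mu|$.
\item If $v$ has a single child $v'$ in $V_j$, the weight is $w=k_v-k_{v'}\ne0$, and $|\lambda^w-1|<4e^{-t_j}/|\mu|$.
\end{itemize}
In the last two cases $w\in R_1(s_j)$, because $j_0$ is large and no $\lambda_l$ equals $1$. The claim follows.

Now let $\{H_t\}$ be the barrier, and set $F_j=\sum_{B\in P_j}H_{s_j}(k_B)$ and $F_{j_0-1}=0$. Then $F_j\le C|k|$. Superadditivity and the claim yield
$$
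F_j\ge\sum_{B\in P_j}H_{s_{j-1}}(k_B)+(s_j-s_{j-1})g_j\ge F_{j-1}+\tfrac38t_jg_j.
$$
Thus $\sum_jt_jg_j\le\frac83C|k|$. On the other hand \eqref{good} gives $\sum_jt_jg_j\ge(\frac12-\frac13)\sum_jt_jn_j$, and we are done.
\end{proof}

\begin{theorem}\label{converge}
Assume that $\mathcal R^*$ has a barrier. Let $L$ be a diagonal $n\times n$ matrix whose first $m$ entries are $\lambda_1,\ldots,\lambda_m$ and whose other entries belong to $\{1,\lambda_1,\ldots,\lambda_m\}$. Let
$$
f(z)=Lz+\sum_{d\ge2}f_d(z,\ldots,z),
$$
where $f_d$ is symmetric, $d$-linear and of norm at most $A^d$ for the maximum norm, with $A\ge1$. Then there is a unique formal solution $h(x)=(x,0)+\sum_{|k|\ge2}h_kx^k$ of
$$
h(\Lambda x)=f\bigl(h(x)\bigr),
$$
and $\|h_k\|\le C^{|k|}$ with $C$ depending only on $A$ and $\lambda$.
\end{theorem}

\begin{proof}
The equation amounts to
$$
h_k=(\lambda^k-L)^{-1}\sum_{d\ge2}\ \sum_{k^1+\cdots+k^d=k}f_d(h_{k^1},\ldots,h_{k^d}),
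$$
where the $k^l$ are nonzero and $h_{e_i}$ is the $i$-th basis vector. Iterating, we write $h_k$ as a sum over the trees of weight $k$. There are at most $(6m)^{|k|}$ of them, and each has at most $2|k|$ edges. By Proposition~\ref{count} each term has norm at most $A^{2|k|}e^{(m+1)C'|k|}$.
\end{proof}

\section{Triangular systems}

In this section and in the next one we fix $\lambda\in(\C^*)^m$ and $\mu\in\C^*$, and assume only that $\lambda^k\ne\mu$ for $|k|\ge2$. We study the equation
\begin{equation}\label{graph}
\phe(\Lambda x)-\mu\phe(x)=g\bigl(x,\phe(x)\bigr),
\end{equation}
which says that the graph of $\phe$ is invariant under $(x,y)\mapsto\bigl(\Lambda x,\mu y+g(x,y)\bigr)$. Here $g$ belongs to the Banach space
$$
\mathcal G=\Bigl\{g=\sum_{|k|\ge2,\ l\ge0}g_{k,l}x^ky^l\Bigm| \|g\|=\sum|g_{k,l}|2^{-|k|}<\infty\Bigr\}.
$$
There is a unique formal solution $\phe=\sum_{|k|\ge2}\phe_k(g)x^k$. By induction, $\phe_k(g)$ is a polynomial of degree at most $|k|$ in finitely many coefficients of $g$.

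The following uniformity principle is well known; see [I], [PM].

\begin{lemma}\label{baire}
If $\phe$ converges for every $g\in\mathcal G$, then there is $C_*\ge1$ such that $|\phe_k(g)|\le C_*^{|k|}$ for all $k$ and all $g$ with $\|g\|\le1$.
\end{lemma}

\begin{proof}
By Baire's theorem there are $A\ge1$ and a closed ball, of center $g_0$ and radius $r<1$, on which $|\phe_k|\le A^{|k|}$ for all $k$. If $\|g\|\le1$, the polynomial $\zeta\mapsto\phe_k\bigl(g_0+\zeta(g-g_0)\bigr)$ is bounded by $A^{|k|}$ for $|\zeta|\le\rho=r/(1+\|g_0\|)$. So its value at $1$ is bounded by $(A/\rho)^{|k|}$.
\end{proof}

We now introduce auxiliary variables $Y_1,\ldots,Y_T$, with radii $B_1,\ldots,B_T>0$. For a power series $F=\sum F_{k,l}x^kY^l$ and $r>0$ we put
$$
|F|_r=\sum|F_{k,l}|\,r^{|k|+|l|}B^l.
$$
This is a submultiplicative norm, and it bounds $F$ on the polydisk
$$
\Pi(r)=\{|x_i|<r,\ |Y_c|<rB_c\}.
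$$
We denote by $\mathcal I$ the ideal generated by the monomials of degree two in $x$, and write $Y_{<c}$ for $(Y_1,\ldots,Y_{c-1})$.

\begin{defi}
A {\it triangular system} of length $T$ consists of radii $B_c$, polynomials $S_c(x)\in\mathcal I$, and power series $A_c(x,Y_{<c})$, $G_c(x,Y_{<c})\in\mathcal I$, for $c=1,\ldots,T$, such that
\begin{gather}
S_c=A_c(x,S_{<c}),\qquad S_c(\Lambda x)-\mu S_c(x)=G_c(x,S_{<c}),\label{tri1}\\
1+\sum_{c'<c}|A_{c'}|_{1/2}\le\tfrac12B_c,\qquad\sum_c|G_c|_{1/2}\le1.\label{tri2}
\end{gather}
\end{defi}

The next result says that one equation \eqref{graph} can carry all the $S_c$ at once. They are stored at different orders in an auxiliary parameter, and the series $A_c$ are used to read them back one after the other.

\begin{prop}\label{simulate}
Let $C_*$ be as in Lemma~\ref{baire}. Then in any triangular system the coefficient of $x^k$ in each $S_c$ has modulus at most $C_*^{|k|}$.
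\end{prop}

\begin{proof}
Let $s$ be a parameter, and put $\eta_c=s^{-2^{T-c}}$. Define recursively power series $Z_c(x,y)$ without constant term, and then $g_s$, by
$$
Z_c=\eta_c^{-1}\Bigl(y-\sum_{c'<c}\eta_{c'}A_{c'}(x,Z_{<c'})\Bigr),\qquad
g_s=\sum_c\eta_cG_c(x,Z_{<c}).
$$
All their coefficients are Laurent polynomials in $s$. Suppose $|s|=1$, and use the norm of $\mathcal G$ on all series in $(x,y)$. By induction \eqref{tri2} gives $\|Z_c\|\le B_c/2$. Hence $g_s\in\mathcal G$ and $\|g_s\|\le1$.

Let $\mathcal O=\C[s][[x]]$. We claim that the solution of \eqref{graph} for $g=g_s$ is
\begin{equation}\label{expansion}
\phe=\sum_c\eta_cS_c+\psi\qquad\hbox{with $\psi\in\mathcal O$.}
\end{equation}
Take for the moment any $\psi\in\mathcal O$ without constant term, and define $\phe$ by \eqref{expansion}. Set $d_c=2^{T-c-1}$ for $c<T$, and $d_T=1$. Let us show by induction on $c$ that
\begin{equation}\label{read}
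Z_c(x,\phe)-S_c\in s^{d_c}\mathcal O.
\end{equation}
Assume this for all indices less than $c$, and take $c'\le c$. Since $d_1\ge\cdots\ge d_{c'-1}=2^{T-c'}$, for any power series $F(x,Y_{<c'})$ we get
\begin{equation}\label{error}
\eta_{c'}\bigl[F\bigl(x,Z_{<c'}(x,\phe)\bigr)-F(x,S_{<c'})\bigr]\in\mathcal O.
\end{equation}
Taking $F=A_{c'}$ for $c'<c$ and recalling \eqref{tri1}, we obtain
$$
\eta_c\bigl(Z_c(x,\phe)-S_c\bigr)\in\sum_{c'>c}\eta_{c'}S_{c'}+\mathcal O,
$$
which yields \eqref{read}. Now \eqref{error} with $F=G_c$ gives
$$
g_s(x,\phe)\in\sum_c\eta_c\bigl(S_c(\Lambda x)-\mu S_c(x)\bigr)+\mathcal O.
$$
Thus \eqref{graph} takes the form $\psi(\Lambda x)-\mu\psi(x)=\Psi(\psi)$, where $\Psi(\psi)\in\mathcal O$. Since $g_s\in\mathcal I$, the series $\Psi(\psi)$ vanishes to order two, and its terms of degree $N$ depend only on the terms of $\psi$ of degree less than $N$. Solving degree by degree we find $\psi\in\mathcal O$, and the claim is proved.

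By \eqref{expansion}, the coefficient of $x^k$ in $S_c$ is a Fourier coefficient of the function $s\mapsto\phe_k(g_s)$ on the unit circle. This function is bounded by $C_*^{|k|}$.
\end{proof}

\section{Polynomial polyhedra}

Our aim is now to build triangular systems with coefficients as large as \eqref{sieve} predicts. The radii $B_c$ grow exponentially with $c$, so we can afford only a bounded number of new equations for each cut, while a cut may involve many monomials. The first lemma shows that $m+1$ combinations of these monomials are enough.

\begin{lemma}\label{generic}
There is $C=C(m)$ with the following property. Let $\sigma_1,\ldots,\sigma_p$ be monomials in $x$ of degree at most $N$, with coefficients of modulus at most $e^L$, where $p,N,L\ge1$. Let $\beta\ge4$ satisfy
$$
\beta\ge C\bigl(p^2N^2(L+\log p\beta)\bigr)^m.
$$
Then there are numbers $\tau_{i,\nu}$ with $\frac12\le|\tau_{i,\nu}|\le1$ such that, for all $x\in\overline\Delta{}^m$,
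$$
\max_{1\le i\le m+1}\Bigl|\sum_\nu\tau_{i,\nu}\sigma_\nu(x)\Bigr|<\beta^{-1}
\quad\Longrightarrow\quad\max_\nu|\sigma_\nu(x)|\le\beta^{-1/2}.
$$
\end{lemma}

\begin{proof}
Put $\Sigma(x)=\max_\nu|\sigma_\nu(x)|$, $\delta=\beta^{-1/2}/p$ and $L'=L+\log p\beta$. To $x\in\overline\Delta{}^m$ we associate a point $x'$ as follows. If $|x_l|<e^{-L'}$ we set $x'_l=0$. Otherwise we take for $\log x'_l$ a point of a fixed grid in $[-L',0]+i[0,2\pi]$ at distance at most $\delta/2N$ from $\log x_l$. The points $x'$ form a set $X$ with at most $(C_1L'N^2p^2\beta)^m$ elements, where $C_1$ is absolute. If $\Sigma(x)>\beta^{-1/2}$ then
\begin{equation}\label{net}
|\sigma_\nu(x)-\sigma_\nu(x')|\le\delta\Sigma(x)\qquad\hbox{for all $\nu$.}
\end{equation}
Indeed, a monomial involving a coordinate that has been replaced by $0$ has modulus at most $1/p\beta$, and the others change by a relative amount at most $\delta$.

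Choose the $\tau_{i,\nu}$ independently and uniformly in the annulus. Fix $i$ and $x'\in X$ with $\Sigma(x')>0$. Varying only the coefficient of the largest monomial, we see that
$$
\Bigl|\sum_\nu\tau_{i,\nu}\sigma_\nu(x')\Bigr|\le4\beta^{-1/2}\Sigma(x')
$$
has probability at most $22/\beta$. If $C$ is large then $(22/\beta)^{m+1}\#X<1$. So we can fix the $\tau_{i,\nu}$ in such a way that at each such $x'$ the inequality fails for some $i$.

Now let $\Sigma(x)>\beta^{-1/2}$. By \eqref{net} we have $\Sigma(x')\ge\Sigma(x)/2$, and for the index $i$ just found
$$
\Bigl|\sum_\nu\tau_{i,\nu}\sigma_\nu(x)\Bigr|>2\beta^{-1/2}\Sigma(x)-p\delta\Sigma(x)=\beta^{-1/2}\Sigma(x)>\beta^{-1}.\qedhere
$$
\end{proof}

We shall use the Ohsawa--Takegoshi theorem [OT] in the following form. There is an absolute constant $C_0$ such that, if $W\subset\C^n\times\{|w|<\rho\}$ is a bounded pseudoconvex open set, then every $L^2$ holomorphic function $\sigma$ on $W\cap\{w=0\}$ extends to a holomorphic function $F$ on $W$ with
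$$
\int_W|F|^2\le C_0\rho^2\int_{W\cap\{w=0\}}|\sigma|^2.
$$

Given polynomials $S_1,\ldots,S_T\in\mathcal I$ and radii $B_c$, consider the polynomial polyhedra
$$
K_c(r)=\{x\mid|x_i|<r\hbox{ for all $i$, and }|S_{c'}(x)|<rB_{c'}\hbox{ for all $c'\le c$}\}.
$$

\begin{lemma}\label{extend}
Let $\frac12\le r'<r\le1$. Assume that there are $A_c(x,Y_{<c})\in\mathcal I$ with $|A_c|_r<\infty$ such that $S_c=A_c(x,S_{<c})$ on $K_{c-1}(r)$. Put $\kappa_0=1$ and $\kappa_c=1+|A_c|_r/B_c$. Let $\sigma(x)\in\mathcal I$ be a polynomial with $|\sigma|\le1$ on $K_T(r)$. Then there is $F(x,Y)\in\mathcal I$ such that $F\bigl(x,S(x)\bigr)=\sigma(x)$ on $K_T(r')$ and
$$
|F|_{r'}\le2\,(1-r'/r)^{-(m+T)}\Bigl(\max_{c\ge0}\kappa_c\Bigr)\prod_{c=1}^TC_2\kappa_c,
$$
where $C_2$ is absolute.
\end{lemma}

\begin{proof}
Let $W_T=\Pi(r)$. For $c=T,\ldots,1$ let $W_{c-1}$ be the set of points $z=(x,Y_{<c})$ of the corresponding polydisk such that $\bigl(z,A_c(z)\bigr)\in W_c$. These open sets are pseudoconvex, and $W_0=K_T(r)$.

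The change of variable $w=Y_c-A_c(z)$ preserves volume and sends $W_c$ into $\{|w|<\kappa_cB_c\}$; the slice $w=0$ is $W_{c-1}$. Applying the extension theorem $T$ times we get $F^0$, holomorphic on $\Pi(r)$, such that $F^0\bigl(x,S(x)\bigr)=\sigma(x)$ on $K_T(r)$ and
$$
\frac1{\operatorname{vol}\Pi(r)}\int_{\Pi(r)}|F^0|^2\le\prod_c\frac{C_0\kappa_c^2}{\pi r^2}\le\prod_c(C_2\kappa_c)^2.
$$
The monomials are orthogonal on $\Pi(r)$. So the Cauchy--Schwarz inequality gives
$$
|F^0|_{r'}\le\bigl(1-(r'/r)^2\bigr)^{-(m+T)}\prod_cC_2\kappa_c.
$$

It remains to move $F^0$ into $\mathcal I$. Since $\sigma$ and the $S_c$ vanish to order two, every monomial of $F^0$ not belonging to $\mathcal I$ contains some $Y_c$. In each such monomial replace one factor $Y_c$ by $A_c$. The resulting series $F$ lies in $\mathcal I$ and has the same values at the points $\bigl(x,S(x)\bigr)$ with $x\in K_T(r')$. Its norm has been multiplied at most by $2\max_c\kappa_c$.
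\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{necessary}
Assume that the formal solution of \eqref{graph} converges for every $g\in\mathcal G$. Then $R_\mu$ has a barrier.
\end{theorem}

\begin{proof}
Set
$$
J=m+1,\quad Q=20J,\quad\ell_j=Q^j,\quad\beta_j=e^{\ell_j/10J},\quad r_j=\tfrac12+2^{-j},
$$
so that $\beta_j=\beta_{j-1}^{Q}$. We work with $j\ge j_0$, where $j_0$ is large and depends only on $m$. Let
$$
I_j=\{k\in R_\mu(\ell_j)\mid|k|\le\ell_j^2\},
$$
and define $E_{j_0}=\overline\Delta{}^m$ and
$$
E_{j+1}=\bigl\{x\in E_j\bigm| |x^k|\le\beta_j^{-1/2}\|x^k\|_{E_j}\hbox{ for all $k\in I_j$}\bigr\}.
$$
By Lemma~\ref{discrete}, with $\theta=1/20J$, it suffices to show that all the $E_j$ contain a fixed polydisk.

For $k\in I_j$ let $\sigma_{j,k}=x^k/\|x^k\|_{E_j}$. Since $E_{j+1}\supseteq\beta_j^{-1/2}E_j$, the coefficient of this monomial is at most $e^{\ell_j|k|}\le e^{\ell_j^3}$. Moreover $\#I_j\le(\ell_j^2+1)^m$. As $\beta_j$ is exponential in $\ell_j$, Lemma~\ref{generic} applies with $\beta=\beta_j$, and provides numbers $\tau_{j,i,k}$. We index the variables $Y_c$ by the pairs $c=(j,i)$ with $j\ge j_0$ and $1\le i\le J$, in lexicographic order, and put
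$$
S_c=\beta_j^{3i+1}\sum_{k\in I_j}\tau_{j,i,k}\,\sigma_{j,k},\qquad B_c=\beta_j^{3i}.
$$
An empty sum is zero. We call $j$ the {\it stage} of $c$.

Let $K^j(r)$ be the polyhedron defined by all the indices of stage less than $j$. Then
\begin{equation}\label{inside}
K^j(r)\subseteq E_j\qquad\hbox{for $r\le1$.}
\end{equation}
This is clear for $j=j_0$. A point of $K^{j+1}(r)$ lies in $K^j(r)\subseteq E_j$ and satisfies $|\sum_k\tau_{j,i,k}\sigma_{j,k}|<\beta_j^{-1}$ for all $i$. Hence it lies in $E_{j+1}$, by the choice of the $\tau_{j,i,k}$.

Next we construct, by induction on $j$, series $A_c$, $G_c\in\mathcal I$ for $c=(j,i)$. They will involve only $x$ and the variables of stage less than $j$, and will satisfy \eqref{tri1} on $K^j(r_{j+1})$ together with
\begin{equation}\label{norms}
|A_c|_{r_{j+1}}\le\beta_j^{3i+2},\qquad|G_c|_{r_{j+1}}\le e^{-\ell_j/2}.
\end{equation}
Assume this has been done for the stages less than $j$. By \eqref{inside} we have $|\sigma_{j,k}|\le1$ on $K^j(r_j)$. So Lemma~\ref{extend}, with $r=r_j$ and $r'=r_{j+1}$, gives series $F_{j,k}\in\mathcal I$ such that $F_{j,k}(x,S)=\sigma_{j,k}$ on $K^j(r_{j+1})$.

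Let us estimate their norms. There are at most $Jj$ previous indices, and $\kappa_c\le2\beta_{j'}^2$ if $c$ has stage $j'$. Furthermore $\prod_{j'<j}\beta_{j'}\le\beta_{j-1}^2$ and $1-r_{j+1}/r_j\ge2^{-j-1}$. Therefore
$$
|F_{j,k}|_{r_{j+1}}\le e^{O(j^2)}\beta_{j-1}^{4J+2}\le e^{O(j^2)}\beta_j^{1/4},
$$
with implied constants depending only on $m$. Since $j_0$ is large, it follows that $\sum_{k\in I_j}|F_{j,k}|_{r_{j+1}}\le\beta_j$. Now put
$$
A_c=\beta_j^{3i+1}\sum_{k\in I_j}\tau_{j,i,k}F_{j,k},\qquad
G_c=\beta_j^{3i+1}\sum_{k\in I_j}\tau_{j,i,k}(\lambda^k-\mu)F_{j,k}.
$$
Then \eqref{tri1} and the first bound in \eqref{norms} are clear. The second bound is where the small divisors are used: we have $|\lambda^k-\mu|<e^{-\ell_j}$ on $I_j$, while $\beta_j^{3i+2}\le\beta_j^{5J}=e^{\ell_j/2}$. This completes the induction.

For $c=(j,i)$, the bounds \eqref{norms} give
$$
1+\sum_{c'<c}|A_{c'}|_{1/2}\le1+2\beta_{j-1}^{3J+2}+2\beta_j^{3i-1}\le\tfrac12B_c,
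$$
and also $\sum_c|G_c|_{1/2}\le J\sum_{j\ge j_0}e^{-\ell_j/2}\le1$. So every initial segment of our construction is a triangular system.

Apply Proposition~\ref{simulate} to $S_{(j,1)}$. We get $\frac12\beta_j^4/\|x^k\|_{E_j}\le C_*^{|k|}$, and therefore
$$
\beta_j^{-1/2}\|x^k\|_{E_j}\ge C_*^{-|k|}\qquad\hbox{for all $j$ and all $k\in I_j$.}
$$
Thus the polydisk of radius $1/C_*$ satisfies all the inequalities defining the sets $E_j$.
\end{proof}

\section{Linearization theorems}

From now on $\lambda$ is again non-resonant. We first close the circle of implications.

\begin{prop}\label{circle}
The vector $\lambda$ satisfies the Reinhardt condition if and only if $\mathcal R^*$ has a barrier.
\end{prop}

\begin{proof}
One direction is Proposition~\ref{barrier} followed by Lemma~\ref{weak}. Conversely, assume that $\mathcal R^*$ has a barrier. Theorem~\ref{converge}, applied to the maps $\bigl(\Lambda x,\lambda_iy+g(x,y)\bigr)$, shows that the solution of \eqref{graph} with $\mu=\lambda_i$ always converges. By Theorem~\ref{necessary} each $R_{\lambda_i}$ has a barrier. Hence so does $\mathcal R$, and Proposition~\ref{barrier} applies.
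\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a)$\Rightarrow$(b). Since no $\lambda_i$ equals $1$, the differential $df_p$ is diagonalizable, with eigenvalues $\lambda_1,\ldots,\lambda_m,1,\ldots,1$. The map $h$ of Theorem~\ref{converge} parametrizes the required manifold.

(a)$\Rightarrow$(c). Near $p$ the endomorphism $df$ of $TM|_S$ is diagonalizable with constant eigenvalues, and so its eigenspaces form holomorphic subbundles. Choose coordinates $(x,u)$ with $S=\{x=0\}$ such that the $\partial/\partial x_i$ are eigenvectors along $S$. Then $f(x,u)=(\Lambda x,u)+O(\|x\|^2)$. Apply Theorem~\ref{converge} at each point $(0,u)$. The coefficients $h_k(u)$ are holomorphic in $u$, and the bounds are uniform. Hence $h(x,u)=(x,u)+\sum h_k(u)x^k$ is a local biholomorphism, and $f\circ h(x,u)=h(\Lambda x,u)$.

(b)$\Rightarrow$(a) and (c)$\Rightarrow$(a). Take coordinates $(x,u)$ centered at $p$ with $S=\{x=0\}$. We use two kinds of test maps. The first is
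\begin{equation}\label{first}
f(x,u)=\bigl(\Lambda x,\ u_1+g(x,u_1),\ u_2,\ldots\bigr),\qquad g\in\mathcal G.
\end{equation}
For the second, which occurs only if $m\ge2$, fix $i$ and let $x'$ be $x$ with the coordinate $x_i$ omitted. The map multiplies $x_l$ by $\lambda_l$ for $l\ne i$, fixes $u$, and acts on $x_i$ by
\begin{equation}\label{second}
x_i\mapsto\lambda_ix_i+g(x',x_i),
\end{equation}
where $g$ is in the space $\mathcal G$ relative to the $m-1$ variables $x'$.

All these maps fix $S$ pointwise and satisfy the hypotheses of both (b) and (c). Either assertion gives a convergent immersion $h$, through $p$ and transversal to $S$, with $h\circ\Lambda=f\circ h$. The image of $dh_0$ is the only invariant complement of $T_pS$, namely $\{u=0\}$. Composing $h$ with a linear map commuting with $\Lambda$ we can therefore assume that $h(x)=(x,0)+O(\|x\|^2)$.

By non-resonance, the components of $h$ on which $f$ acts linearly are linear. Thus for \eqref{first} the $u_1$-component of $h$ solves \eqref{graph} with $\mu=1$. For \eqref{second} the $x_i$-component of $h$, restricted to $x_i=0$, solves \eqref{graph} in the variables $x'$ with $\mu=\lambda_i$. Theorem~\ref{necessary} then gives barriers for $R_1$ and for $\{k\in R_{\lambda_i}\mid k_i=0\}$; a gauge in the variables $x'$ is also a gauge in the variables $x$, independent of $k_i$. So $\mathcal R^*$ has a barrier, and we conclude by Proposition~\ref{circle}.
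\end{proof}

\begin{proof}[Proof of Theorem~\ref{siegel}]
The first assertion is Theorem~\ref{converge} with $n=m$.

For the converse, let $\lambda'\in(\C^*)^{m'}$ list the distinct eigenvalues of $\Lambda$. Choose coordinates $x\in\C^{m'}$, one for each of them. Given $i$, there is a further coordinate $y$ with eigenvalue $\lambda'_i$. For $g\in\mathcal G$ consider the germ obtained from $\Lambda$ by adding $g(x,y)$ to the $y$-component. It has a linearization tangent to the identity, and the $y$-component of this linearization, restricted to the $x$-space, solves \eqref{graph} for $\lambda'$ and $\mu=\lambda'_i$. By Theorem~\ref{necessary}, the family $\mathcal R$ of $\lambda'$ has a barrier $\{H_t\}$.

Let $\pi\colon\N^m\to\N^{m'}$ add up the entries corresponding to equal eigenvalues. If $H$ is the gauge of $D$, then $H\circ\pi$ is the gauge of the set of points each of whose coordinates is bounded in modulus by the corresponding coordinate of one point of $D$. Hence $\{H_t\circ\pi\}$ is a barrier for the family $\mathcal R$ of $\lambda$.
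\end{proof}

\begin{remark}
The proof of Theorem~\ref{converge} uses only the bound \eqref{treebound}. So the assertions of Theorem~\ref{main} are also equivalent to \eqref{treebound}. In other words, in this problem Siegel's majorant is sharp: when it diverges, no cancellation can restore convergence for all maps.
\end{remark}

\begin{remark}\label{missing}
Let $\lambda$ be any non-resonant vector, and suppose that all germs of $(\C^m,0)$ with linear part $\Lambda$ are linearizable. The maps \eqref{second} do not involve $u$, and so each family $\{k\in R_{\lambda_i}\mid k_i=0\}$ has a barrier. To get the converse in Theorem~\ref{siegel} in general, only a barrier for $R_1$ is missing. Our argument produces one by using a direction of fixed points, or a second copy of each eigenvalue.
\end{remark}

\section{Examples and applications}

We start by exhibiting multipliers beyond the reach of the Bryuno condition.

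\begin{proof}[Proof of Theorem~\ref{example}]
Write $\langle y\rangle$ for the distance from $y\in\R$ to $\Z$, and $|w|$ for the $\ell^1$-norm of an integer vector. Choose $\alpha\in\R^{m-1}$ with $\alpha_1$ badly approximable and
$$
\langle q\cdot\alpha\rangle\ge c|q|^{-\tau}\qquad\hbox{for all $q\in\Z^{m-1}\setminus\{0\}$,}
$$
for some $0<c\le\frac12$ and $\tau\ge1$. Since $\alpha_1$ is badly approximable, any $C/\delta$ consecutive multiples of $\alpha_1$ meet every arc of length $\delta$ in $\R/\Z$. So we can choose integers $L_1=2$ and $2L_n\le L_{n+1}\le Ce^{L_n}$ in such a way that the arcs
$$
-L_n\alpha_1+[e^{-L_n},2e^{-L_n}]
$$
are nested: it suffices to place $-L_{n+1}\alpha_1$ in the first half of the $n$-th arc. Let $\alpha_m$ be their common point, and set $\lambda_i=e^{2\pi\sqrt{-1}\alpha_i}$ and $w_n=L_ne_1+e_m$. For $k=w_n+e_1$ we have $\eps(k)\le4\pi e^{-L_n}=4\pi e^{2-|k|}$. In particular, the tails of the Bryuno series do not tend to zero.

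We now locate all the small divisors. Take $w=(a,b)\in\Z^{m-1}\times\Z$ with $N=|w|\ge1$, and let $n$ be the least index such that
$$
2Ne^{-L_n}\le\tfrac c2(NL_n)^{-\tau}.
$$
If $n>1$, minimality gives $e^{L_{n-1}}\le CN^{2\tau+2}$. Thus in all cases $L_n\le CN^{2\tau+2}$. Write
$$
a\cdot\alpha+b\alpha_m=(a-bL_ne_1)\cdot\alpha+b(\alpha_m+L_n\alpha_1).
$$
If $w\ne bw_n$, the distance of this number from $\Z$ is at least $\frac c2(NL_n)^{-\tau}$, and so it is bounded below by a fixed negative power of $N$, up to a constant. If $w=bw_n$, the distance is at least $e^{-L_n}$. In particular the $\lambda_i$ are multiplicatively independent.

It follows that there are $c',\gamma>0$ such that every $k\in\mathcal R(t)$ satisfies one of the following:
\begin{itemize}
\item[(i)] $|k|\ge c'e^{\gamma t}$;
\item[(ii)] $k=bw_n+e_i$ for some $n$ and $i$, with $b\ge1$ and $t\le L_n$.
\end{itemize}
A barrier for the first family is $|k|\int_0^t(c'e^{\gamma s})^{-1}ds$. For the second family take
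$$
H_t(k)=\min\{tk_m,\,2|k|\}.
$$
This is the gauge of the union of $\{x\in\overline\Delta{}^m\mid|x_m|\le e^{-t}\}$ with the polydisk of radius $e^{-2}$. If $k$ is as in (ii) then $k_m\ge1$ and $tk_m\le2bL_n\le2|k|$; so $H_s(k)=sk_m$ for all $s\le t$, and $\{H_t\}$ is a barrier. By Proposition~\ref{barrier}, $\lambda$ satisfies the Reinhardt condition. The last assertion follows from Theorem~\ref{siegel}.
\end{proof}

Let us go back to self-maps fixing a submanifold. In codimension one the Bryuno condition cannot be removed from [ABT, Prop.~8.1(iii)], even if we do not ask for the dynamics on the disk to be linear:

\begin{cor}
Let $b\in S^1$ be neither a root of unity nor a Bryuno multiplier. Then there is a germ $f(x,u)=\bigl(bx,u+g(x,u)\bigr)$ at the origin of $\C^2$, fixing $S=\{x=0\}$ pointwise, with no invariant holomorphic disk through the origin transversal to $S$.
\end{cor}

\begin{proof}
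Such a disk is the graph of a convergent solution of \eqref{graph} with $\mu=1$. If it existed for every $g\in\mathcal G$, then $R_1$ would have a barrier by Theorem~\ref{necessary}. For $m=1$ we have $\mathcal R^*=R_1$. So $b$ would satisfy the Reinhardt condition by Proposition~\ref{circle}, and the Bryuno condition by Remark~\ref{rembr}.
\end{proof}

Finally, when $S$ is compact the local linearizations control the embedding of $S$ itself.

\begin{cor}
Let $S\subset M$ be a compact connected submanifold, and take $f\in\End(M,S)$ such that $df$ is diagonalizable on every fiber of $N_S$. Assume that the eigenvalues at one point are nonzero and non-resonant, and satisfy the Reinhardt condition. Then $f$ is conjugate, near $S$, to the action of $df$ on a neighborhood of the zero section of $N_S$. In particular, $S$ is comfortably embedded in $M$ in the sense of {\rm[ABT, \S2]}.
\end{cor}

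\begin{proof}
The characteristic polynomial of $df$ on $N_S$ is constant, because $S$ is compact. The eigenspaces of $df$ for the eigenvalues different from $1$ identify $N_S$ with a complement of $TS$ in $TM|_S$. By Theorem~\ref{main}, near each point of $S$ there is a conjugacy from $N_S$ to $M$ which is the identity on $S$ and induces this identification. By the uniqueness in Theorem~\ref{converge} these conjugacies agree on the overlaps. The last assertion holds because the zero section of a vector bundle is comfortably embedded [ABT, Example~2.3].
\end{proof}

\end{document}
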